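\documentclass[11pt]{article}
\usepackage[a4paper,scale=0.8]{geometry}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\step}[1]{\underline{\emph{#1}}:}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{result*}{Main result}

\begin{document}

\title{Supersonic soliton resolution in generic FPU-type chains}
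\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study FPU-type chains whose smooth convex potential is generic in the sense of Baire and prove that solitary waves are the only carriers of supersonic energy. For all times outside a set of density zero, any finite-energy solution, however large, splits into solitary waves and a remainder whose energy moves asymptotically no faster than sound. The waves may have different profiles on even and odd sites, but only for a null set of speeds. The main step is a Liouville theorem that excludes all other recurrent supersonic pulses, whether periodic, quasi-periodic, or chaotic, in the sense of invariant measures.
\end{abstract}

\noindent Keywords: \emph{nonlinear lattice waves}, \emph{soliton resolution}, \emph{Liouville theorem}, \emph{generic potentials}

\smallskip
\noindent MSC (2020): 37K60, 37K40, 37C20

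\tableofcontents

\section{Introduction}

A Fermi-Pasta-Ulam or FPU-type chain is an infinite row of unit masses joined by identical nonlinear springs. In terms of the distances $r_j$ and the velocities $v_j$ it evolves according to
\begin{align}\label{FPU}
\dot r_j=v_{j+1}-v_j\,,\qquad \dot v_j=f(r_j)-f(r_{j-1})\,,\qquad j\in\Z\,,
\end{align}
where the force $f=\Phi'$ is the derivative of the interaction potential. Many such chains possess solitary waves that travel faster than sound \cite{FW94}. Their shape is known in detail near the sound speed \cite{FP99} and in the high-energy limit, which Herrmann \cite{Her17} has analyzed for exponentially growing forces.

The interest in these waves comes from the expectation, voiced also in \cite{Her17}, that general solutions are composed of them. This is the lattice version of the soliton resolution conjecture. For the integrable Toda chain and decaying data it is a theorem outside the sound cone \cite{KT09}. For non-integrable chains, all results on infinite time intervals that we are aware of start close to a solitary wave or to a superposition of such waves. They concern the near-sonic regime \cite{FP02,FP04,Miz09,Miz13} and fast waves in singular potentials \cite{HM19}.

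The basic obstacle for general data is that nothing obvious prevents a localized pulse from outrunning its own radiation while it changes shape forever. Traveling breathers with periodic internal motion have been studied by perturbative methods \cite{BMR04,IJ05}, but large pulses might equally well oscillate in a quasi-periodic or chaotic way. The same difficulty arises for dispersive PDEs. It has been overcome for special models such as the energy-critical wave equation \cite{DJKM17,JL23}, and Komech \cite{Kom14} conjectures that attraction to solitons holds for \emph{generic} translation-invariant Hamiltonian equations.

In this paper we remove this obstacle for supersonic motion in generic FPU-type chains and deduce a time-averaged resolution theorem for solutions of arbitrary size. We use no smallness, no integrability, and no information on the uniqueness or stability of solitary waves.

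\subsection{Solitary waves and stationary ensembles}

We work with convex potentials and normalize the sound speed to $1$.

\begin{assumption}[properties of the force function]\label{Ass}
The force belongs to
\[
\calF^k:=\big\{f\in C^k(\R)\;:\;f(0)=0\,,\;\;f'(0)=1\,,\;\;f'>0\big\}
\]
for some $2\le k\le\infty$. This set carries the topology of locally uniform convergence of the derivatives up to order $k$.
\end{assumption}

The map $f\mapsto\ln f'$ identifies $\calF^\infty$ with a Fr\'echet space, so Baire's theorem applies. A property is \emph{generic} if it holds on a countable intersection of open and dense subsets of $\calF^\infty$.

We write $z=(r,v)$, denote by $\|\cdot\|$ the norm of $\ell^2(\Z;\R^2)$, and mean by a \emph{solution} a nontrivial solution to \eqref{FPU} with values in this space. The energy
\[
H=\sum_j e_j\,,\qquad e_j:=\tfrac12v_j^2+\Phi(r_j)
\]
is conserved and bounds $\|z(t)\|$, so solutions exist for all $t\in\R$. A \emph{solitary wave} with speed $\si\neq0$ is a solution with
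\begin{align}\label{SW}
z_{j+2}(t+2/\si)=z_j(t)\qquad\text{for all $j$ and $t$}\,.
\end{align}
Thus $z_j(t)$ is a function of $j-\si t$ on the even sites and also on the odd sites. We call the wave \emph{classical} if the two profiles coincide and \emph{supersonic} if $|\si|>1$. The reason for admitting two profiles is explained at the end of \S\ref{sec:per}.

To describe more complicated pulses, we identify two nonzero states if they differ by a lattice shift. A \emph{stationary ensemble} is a Borel probability measure on this quotient that is invariant under \eqref{FPU}. Every solitary wave and every periodic or quasi-periodic moving breather carries such a measure, and so does every invariant set that is compact modulo shifts. The following result is proven in Appendix~\ref{app} by a monotonicity argument from \cite{MM00,Miz09}.

\begin{proposition}[speed and localization]\label{Prop:Speed}
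For any ergodic stationary ensemble there exists a speed $\si\in\R$ such that almost every solution is \emph{coherent with speed $\si$}, which means
\begin{align}\label{Coh}
\sum_{|j-\si t|\ge\eps|t|}e_j(t)\quad\xrightarrow{\;t\to\pm\infty\;}\quad0\qquad\text{for all}\quad\eps>0\,.
\end{align}
Moreover, for any $\si>1$ there exists $a_0>0$ such that every coherent solution with speed $\si$ satisfies
\begin{align}\label{Loc}
|z_j(t)|\le C_\eps\exp\big(\eps|t|-a_0|j-\si t|\big)\qquad\text{for all}\quad\eps>0\,,
\end{align}
where $C_\eps$ depends on the solution but not on $j$ or $t$.
\end{proposition}

\subsection{Main result and discussion}

To say how fast energy moves, we label it from right to left by $\mu\in(0,H)$ and define the position of the \emph{parcel} $\mu$ by
\[
X(\mu,t):=\max\Big\{j\;:\;\sum_{i\ge j}e_i(t)\ge\mu\Big\}\,.
\]
A solution is \emph{$\eps$-resolved at time $t$} if there exist $L\ge1/\eps$, disjoint bounded intervals $I_1,\dots,I_n\subset\Z$ with $n\ge0$, and supersonic solitary waves $Z^1,\dots,Z^n$ such that
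\begin{align}\label{Res1}
\sum_{l=1}^n\;\sup_{0\le s\le L}\big\|1_{I_l}\,z(t+s)-Z^l(s)\big\|\le\eps
\end{align}
and
\begin{align}\label{Res2}
\Big|\Big\{\mu\;:\;X(\mu,t)\notin I_1\cup\dots\cup I_n\,,\quad|X(\mu,t+L)-X(\mu,t)|>(1+\eps)L\Big\}\Big|\le\eps\,.
\end{align}
In words, each interval contains a solitary wave during a long observation period, and nearly all the remaining energy is nearly as slow as sound or slower. Theorems \ref{Thm:Rigid}, \ref{Thm:Res}, and \ref{Thm:Emerge} together give the following statement.

\begin{result*}
A generic force $f\in\calF^\infty$ has the following properties.
\begin{enumerate}
\item \emph{Rigidity.} Every ergodic stationary ensemble with speed $|\si|>1$ is concentrated on solitary waves. The speeds of non-classical supersonic solitary waves form a set of Lebesgue measure zero.
\item \emph{Resolution.} For all $E,\eps>0$ there exists $T_0$ such that, for any $T\ge T_0$, every solution with $H\le E$ is $\eps$-resolved at all times $t\in[0,T]$ outside a set of measure $\eps T$.
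\item \emph{Emergence.} If a solution satisfies $\limsup_{t\to\infty}\sum_{j\ge\si_0t}e_j(t)>0$ for some $\si_0>1$, then suitable shifts of $z(t_n)$ converge, componentwise and along some sequence $t_n\to\infty$, to the state of a solitary wave with speed at least $\si_0$.
\end{enumerate}
\end{result*}

The first part shows in particular that every supersonic quasi-periodic moving breather satisfies \eqref{SW}. By the second part and a diagonal argument, each solution is $\eps(t)$-resolved along a set of times of density one, with $\eps(t)\to0$. The third part is a sharp speed limit: no positive amount of energy outruns all solitary waves whose energy is at most $H$.

The result falls short of the strongest form of the conjecture in three respects. It does not cover any explicitly given potential. It does not describe the subsonic remainder, which may contain breathers. Finally, it does not assert that the number and the parameters of the waves $Z^l$ converge as $t\to\infty$, since we do not exclude that a parcel alternates between long fast and long slow phases.

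The proof of rigidity compares two dimensions. A supersonic pulse leaves all linear waves behind, so it sees an effectively dissipative dynamics, and the coherent pulses form sets of finite dimension. The absence of radiation, on the other hand, imposes infinitely many conditions on an aperiodic pulse. If these conditions are independent under variations of $f$, they cannot be met for a typical force. The independence is delicate because $f$ depends on one variable only, so every perturbation acts on all springs at once. We obtain it in \S\ref{sec:rough} and \S\ref{sec:trans} by first passing to forces whose $k$-th derivative is rough, which allows us to tell the springs apart. The dimensions are counted in \S\ref{sec:per} and \S\ref{sec:aper}. We return to smooth forces in \S\ref{sec:gen} and treat general solutions in \S\ref{sec:res}.

Several ideas come from earlier work. The reduction of long-time asymptotics to a Liouville theorem for non-radiating solutions is due to Martel and Merle \cite{MM00}. Compact attractors and invariant measures were brought to soliton resolution by Tao \cite{Tao07} and Chatterjee \cite{Cha14}, and Sigal \cite{Sig93} showed that radiation destroys given periodic and quasi-periodic solutions under generic perturbations. Our covering argument follows the dimension bounds of Mallet-Paret \cite{Mal76} and Ma\~n\'e \cite{Man81}, and the elimination of parameters is modeled on \cite{Sma65,SYC91}.

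\section{Analysis of supersonic solutions}

Eliminating the velocities from \eqref{FPU} gives
\begin{align}\label{Second}
\ddot r_j=\Delta f(r)_j:=f(r_{j+1})-2f(r_j)+f(r_{j-1})\,,
\end{align}
and $v\in\ell^2$ is determined by $\dot r$. The chain is invariant under the reflection $(r_j,v_j)(t)\mapsto(r_{-j},v_{1-j})(-t)$, which preserves speeds, and under the time reversal $(r,v)(t)\mapsto(r,-v)(-t)$, which changes their sign.

We also need smooth substitutes for the positions $X$. For $\alpha>0$ we set $\psi(x):=1/(1+e^{-\alpha x})$ and define for $z\neq0$ the quantities
\begin{gather*}
M(z,x):=\sum_j\psi(j-x)e_j\,,\qquad\varrho(z,x):=\sum_j\psi'(j-x)e_j\,,\\
V(z,x):=-\frac1{\varrho(z,x)}\sum_j\big(\psi(j+1-x)-\psi(j-x)\big)f(r_j)v_{j+1}\,.
\end{gather*}
Since $\dot e_j=f(r_j)v_{j+1}-f(r_{j-1})v_j$, we have
\begin{align}\label{Balance}
\tfrac{\mathrm d}{\mathrm dt}M\big(z(t),x(t)\big)=\varrho\,(V-\dot x)
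\end{align}
along any path $x(t)$. For $0<\mu<H$, the equation $M(z,x)=\mu$ has a unique root $x_\mu(z)$, and this root moves according to $\dot x=V$. The inequalities $|\psi''|\le\alpha\psi'$ and $\frac12f(r)^2\le\Phi(r)\max_{|y|\le|r|}f'(y)$ imply
\begin{align}\label{Vbound}
|V|\le C\,,\qquad|\dot\varrho|\le C\varrho
\end{align}
along these paths, where $C$ depends on a bound for $\|z\|$. Given $\si'>1$, we can moreover choose $\alpha$ and $\eta>0$ so small that $e^\alpha\max_{|y|\le\eta}f'(y)\le\si'$, and then the same inequalities yield
\begin{align}\label{Vsmall}
\varrho\,|V|\le\si'\varrho+C\sum_{j\,:\,|r_j|>\eta}\psi'(j-x)\,.
\end{align}
The last sum has at most $\|z\|^2/\eta^2$ terms.

The letters $c$ and $C$ stand for positive constants that may change from line to line. We often use that two functions which agree on a set $A\subset\R$ have equal derivatives at almost every point of $A$ where both are differentiable.

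\subsection{Rough forces}\label{sec:rough}

We fix an integer $k\ge2$ and a force $f_0\in\calF^\infty$ with $\inf f_0'>0$, and choose three sequences.
\begin{enumerate}
\item Functions $\chi_n\in C_c^\infty(\R\setminus\{0\})$ with $0\le\chi_n\le1$ such that, for any $y\neq0$ and any neighborhood $U$ of $y$, infinitely many $\chi_n$ are supported in $U$ and equal $1$ at $y$.
\item Frequencies $\La_n\ge2$ with $\La_{n+1}\ge\La_n^4$ and $\|\chi_n\|_{C^{k+1}}\le\La_n^{1/4}$.
\item Functions $\phi_i\in C_c^\infty(\R\setminus\{0\})$ with $\sum_i\|\phi_i\|_{C^{k+1}}<\infty$ such that no nonzero element of $L^1_{\rm loc}(\R\setminus\{0\})$ is orthogonal to all of them.
\end{enumerate}
For $\la\in[-1,1]^\N$, equipped with the product of the normalized Lebesgue measures, we set
\begin{align}\label{Family}
f_\la(y):=f_0(y)+\sum_n\La_n^{-k-1/2}\chi_n(y)\cos\big(\La_ny-\tfrac{k\pi}2\big)+\sum_i\la_i\phi_i(y)\,.
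\end{align}
By enlarging $\La_1$ and scaling the $\phi_i$ we can make both sums as small in $C^k(\R)$ as we wish, so that in particular $f_\la\in\calF^k$. Until the end of \S\ref{sec:aper}, $f$ is one of these forces and $G:=f^{(k)}$.

\begin{proposition}[independence of superpositions]\label{Prop:Indep}
Let $I$ be a compact interval and $A\subset I$ be measurable. Suppose that one of the following conditions holds.
\begin{enumerate}
\item The countably many functions $b_i$, $g_i$ are Lipschitz on $I$, the $g_i$ are uniformly bounded, we have $\sum_i\|b_i\|_{C^{0,1}}(1+\operatorname{Lip}g_i)<\infty$, and $\sum_ib_iG(g_i)$ agrees on $A$ with a Lipschitz function.
\item The finitely many functions $b_i$, $g_i$ belong to $C^{k+1}(I)$, and $\sum_ib_if(g_i)$ vanishes on $A$.
\end{enumerate}
Then for almost all $y\in A$ and every $i$ with $g_i'(y)\neq0$ we have
\begin{align}\label{Indep}
\sum_{l\,:\,g_l(y)=g_i(y)}b_l(y)=0\,.
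\end{align}
\end{proposition}

\begin{proof}
\step{Increments of $G$} Up to a $C^1$-function, $G$ equals $\sum_n\La_n^{-1/2}\chi_n(y)\cos(\La_ny)$. The terms preceding the $n$-th one have total Lipschitz constant $O(\La_{n-1}^{1/2})$, and those following it have total size $O(\La_{n+1}^{-1/2})$. Hence
\begin{align}\label{Incr}
\La_n^{1/2}\big(G(y+h/\La_n)-G(y)\big)=\chi_n(y)\big(\cos(\La_ny+h)-\cos(\La_ny)\big)+o(1)(1+|h|)
\end{align}
as $n\to\infty$, uniformly as long as both arguments of $G$ stay in a bounded set.

\step{First case} Almost every $y\in A$ is a density point of $A$ at which all $g_l$ are differentiable and at which $g_l(y)=g_{l'}(y)$ implies $g_l'(y)=g_{l'}'(y)$, while $g_l(y)=0$ implies $g_l'(y)=0$. We fix such a point and an index $i$ with $p:=g_i'(y)\neq0$, so that $y_*:=g_i(y)\neq0$. The inequality
\[
|\cos(\La_ny_*+ph)-\cos(\La_ny_*)|\ge\tfrac12
\]
holds on at least one third of the interval $0\le h\le2\pi/|p|$. For large $n$ it therefore holds for some $h_n$ in this interval with $y_n:=y+h_n/\La_n\in A$. The increment of $\sum_lb_lG(g_l)$ between $y$ and $y_n$ is $O(1/\La_n)$, and so is the contribution of the increments of the $b_l$. By \eqref{Incr} and dominated convergence we obtain
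\[
\sum_lb_l(y)\,\chi_n(g_l(y))\Big(\cos\big(\La_ng_l(y)+g_l'(y)h_n\big)-\cos\big(\La_ng_l(y)\big)\Big)\quad\xrightarrow{\;n\to\infty\;}\quad0\,.
\]
We restrict $n$ to those indices for which $\chi_n(y_*)=1$ and $\chi_n$ is supported in a given neighborhood $U$ of $y_*$. The modulus of the sum in \eqref{Indep} is then at most $4\sum|b_l(y)|$, summed over all $l$ with $g_l(y)\in U\setminus\{y_*\}$. This bound tends to zero as $U$ shrinks.

\step{Second case} Differentiating $k$ times, we find that $\sum_ib_i(g_i')^kG(g_i)$ agrees with a $C^1$-function almost everywhere on $A$. The first case applies, and the factor $g_l'(y)^k=g_i'(y)^k$ cancels.
\end{proof}

\subsection{Symmetries and transversality}\label{sec:trans}

Let $z$ be coherent with speed $\si>1$. A \emph{symmetry} is a map $(j,t)\mapsto(\pm j+n,\pm t+s)$ that leaves the function $r$ invariant. The two signs must agree, as otherwise $z$ would also have speed $-\si$. Every symmetry is thus a \emph{translation} or a \emph{reflection} in a point, and two different reflections compose to a nontrivial translation. For a translation, \eqref{Coh} and $r\in\ell^2$ force $n=\si s$. Consequently, either there is no nontrivial translation and we call $z$ \emph{aperiodic}, or the translations are generated by $(N,N/\si)$ with $N\in\N$ and we say that $z$ has \emph{period $N$}. Solitary waves have period $1$ or $2$.

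We first show that rough forces permit no coincidences except for those caused by symmetries.

\begin{proposition}[absence of coincidences]\label{Prop:Coinc}
Let $z$ be coherent with speed $\si>1$.
\begin{enumerate}
\item For almost all $t$ we have $\dot r_j(t)\neq0$ for all $j$.
\item For almost all $t$ we have $r_i(t)\neq r_j(t)$ for all $i\neq j$.
\item For almost all $y\in\R$, the identities $r_j(t)=r_{j'}(t')=y$ and $r_{j+1}(t)=r_{j'\pm1}(t')$ imply that $(j+n,t+s)\mapsto(j'\pm n,t'\pm s)$ is a symmetry.
\end{enumerate}
\end{proposition}

\begin{proof}
Each $r_j$ belongs to $C^{k+2}$ by \eqref{Second}. All identities below hold almost everywhere on the set $A$ in question.

\step{First claim} Suppose that $\dot r_j=0$ on a set $A$ of positive measure. Then $f(r_{j+1})-2f(r_j)+f(r_{j-1})=0$ on $A$. At almost every point of $A$ with $\dot r_{j+1}\neq0$ we have $r_{j+1}\neq r_j$, so the sum in \eqref{Indep} belonging to $r_{j+1}$ equals $1$ or $2$. Proposition \ref{Prop:Indep} therefore gives $\dot r_{j+1}=0$ on $A$, and likewise $\dot r_{j-1}=0$. By induction there is a time with $\dot r=\ddot r=0$, which is impossible for $0\neq z\in\ell^2$.

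\step{Second claim} If $r_i=r_j$ on a set $A$ of positive measure, then
\[
f(r_{i+1})+f(r_{i-1})-f(r_{j+1})-f(r_{j-1})=0\qquad\text{on}\quad A\,.
\]
By Proposition \ref{Prop:Indep} and the first claim we can shrink $A$ so that $r_{i+1}=r_{j\pm1}$ on $A$ with a fixed sign. Since $f$ is injective, \eqref{Second} yields inductively that $r_{i+n}$ and $r_{j\pm n}$ agree on $A$ for all $n\in\Z$, and so do their derivatives. By uniqueness for the initial-value problem, $(i+n,t)\mapsto(j\pm n,t)$ is a symmetry. For $i\neq j$, however, neither of these maps can be one.

\step{Third claim} The critical values of the $r_j$ form a null set, and each $r_j$ has countably many inverse branches on $\{\dot r_j\neq0\}$. It thus suffices to consider one branch $t(y)$ of $r_j$ and one branch $\tilde t(y)$ of $r_{j'}$. We set
\[
g_n(y):=r_{j+n}(t(y))\,,\quad\omega(y):=\dot r_j(t(y))^2\,,\qquad\tilde g_n(y):=r_{j'\pm n}(\tilde t(y))\,,\quad\tilde\omega(y):=\dot r_{j'}(\tilde t(y))^2\,,
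\]
so that $g_0(y)=\tilde g_0(y)=y$. Equation \eqref{Second} becomes
\begin{align}\label{Hodo}
\omega g_n''+\tfrac12\omega'g_n'=\Delta f(g)_n\,,
\end{align}
and the cases $n=0$ and $n=1$ combine to
\begin{align}\label{Curv}
g_1''=\frac{f(g_2)-(2+p)f(g_1)+(1+2p)f(g_0)-pf(g_{-1})}{\omega}\,,\qquad p:=g_1'\,.
\end{align}
The same formulas hold with tildes. On $A:=\{g_1=\tilde g_1\}$ we have $p=\tilde p\neq0$, and the two versions of \eqref{Curv} agree. By the second claim, the value $g_0=\tilde g_0$ is taken by no other $g_n$ or $\tilde g_n$, and the same is true for $g_1=\tilde g_1$. Proposition \ref{Prop:Indep} thus provides
\[
(1+2p)\big(\omega^{-1}-\tilde\omega^{-1}\big)=(2+p)\big(\omega^{-1}-\tilde\omega^{-1}\big)=0
\]
and hence $\omega=\tilde\omega$ on $A$. Now \eqref{Hodo} gives inductively $g_n=\tilde g_n$ and $g_n'=\tilde g_n'$ on $A$ for all $n$. The sequences $r_{j+n}(t(y))$ and $r_{j'\pm n}(\tilde t(y))$ therefore coincide, and their time derivatives agree up to a common sign. The claim follows again from uniqueness.
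\end{proof}

The next result is the transversality statement on which everything else rests. We set $J:=\Z$ if $z$ is aperiodic and $J:=\{1,\dots,N\}$ if $z$ has period $N$.

\begin{proposition}[transversality]\label{Prop:Trans}
Let $z$ be coherent with speed $\si>1$. Suppose that $\xi$ is invariant under all symmetries of $z$ and satisfies
\begin{align}\label{Lin}
\ddot\xi=\Delta\big(f'(r)\xi\big)\,,\qquad|\xi_j(t)|+|\dot\xi_j(t)|\le C\exp\big(C|j-\si t|-\beta|t|\big)\,,
\end{align}
where $\beta>0$ in the aperiodic case and $\beta=0$ otherwise. Then the expressions
\[
B(\xi,\phi_i):=\sum_{j\in J}\int_\R\xi_j(t)\,\phi_i(r_j(t))\dd t
\]
converge absolutely. If they vanish for all $i$, then $\xi$ is a constant multiple of $\dot r$.
\end{proposition}

\begin{proof}
\step{Sum over a level set} We fix a compact interval $I\not\ni0$. The derivatives of $r$ up to order $k+2$ are bounded, and $\xi_j\in C^{k+1}$. If $j\in J$ and $r_j(t)\in I$, then \eqref{Loc} gives $|j-\si t|\le\eps|t|+C_\eps$ for every $\eps>0$. Together with \eqref{Lin} this implies
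\begin{align}\label{OnLevel}
|t|\le C(1+|j|)\,,\qquad|\partial_t^l\xi_{j+n}(t)|\le Ce^{-c|j|}\quad\text{for}\quad l\le k+1\,,\;\;|n|\le1\,,
\end{align}
and in particular the absolute convergence. By the area formula and the first claim in Proposition \ref{Prop:Coinc}, we have $B(\xi,\phi_i)=\int\phi_i\ell\dd y$ with
\[
\ell(y):=\sum_{j\in J}\;\sum_{t\,:\,r_j(t)=y}\frac{\xi_j(t)}{|\dot r_j(t)|}\,,\qquad\ell\in L^1_{\rm loc}(\R\setminus\{0\})\,.
\]
Our hypothesis therefore means $\ell=0$ almost everywhere.

\step{Removal of slow crossings} Let $\gamma>0$ and $\gamma_j:=\gamma(1+|j|)^{-3}$. We denote by $A$ the set of all $y\in I$ such that $\ell(y)=0$ and such that $|\dot r_j(t)|>3\gamma_j$ holds for every term in $\ell(y)$. The area formula and \eqref{OnLevel} show
\[
|I\setminus A|\le C\sum_j(1+|j|)\gamma_j\le C\gamma\,.
\]
We choose a smooth function $\vartheta$ that equals $0$ on $[-2,2]$ and $1$ outside $[-3,3]$, and obtain $\tilde\ell$ from $\ell$ by inserting the factor $\vartheta(\dot r_j/\gamma_j)$ into each term. Then $\tilde\ell=0$ on $A$.

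On $I$, the function $\tilde\ell$ is a sum over \emph{branches}, by which we mean those components of $\{|\dot r_j|>\gamma_j\}$ that contain a time with $r_j\in I$ and $|\dot r_j|\ge2\gamma_j$. A branch contains an interval of length $c\gamma_j$ around this time, so at most $C(1+|j|)/\gamma_j$ branches belong to site $j$. The contribution of a branch is a function of $y$ that vanishes near the ends of its domain. Its extension by zero has $C^{k+1}(I)$-norm at most $C(1+|j|)^Ce^{-c|j|}$, where $C$ now depends on $\gamma$. Consequently, $\tilde\ell\in C^{k+1}(I)$ can be differentiated term by term, and $\tilde\ell^{(k+1)}=0$ almost everywhere on $A$.

\step{Separation of the terms} Equations \eqref{Second} and \eqref{Lin} give
\[
\partial_t^{k+2}r=\Delta\big(G(r)\dot r^{k}\big)+\dots\,,\qquad\partial_t^{k+1}\xi=\Delta\big(G(r)\dot r^{k-1}\xi\big)+\dots\,,
\]
where the dots stand for $C^1$-functions. A branch with inverse function $t(y)$ thus contributes to $\tilde\ell^{(k+1)}$ a term
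\[
b_{-1}G(g_{-1})+b_0G(g_0)+b_1G(g_1)+\tilde b\,,\qquad g_n(y):=r_{j+n}(t(y))\,.
\]
The $C^{0,1}(I)$-norms of $b_n$ and $\tilde b$ are at most $C(1+|j|)^Ce^{-c|j|}$, and $g_n$, extended by constants, has Lipschitz constant at most $C/\gamma_j$. At levels $y\in A$ that are attained by the branch, the cutoff is locally equal to $1$ and the quotient rule yields
\begin{align}\label{Coeff}
b_0=0\,,\qquad b_{\pm1}=\frac{\dot r_{j\pm1}^{\,k-1}\,\big(\xi_{j\pm1}\dot r_j-\xi_j\dot r_{j\pm1}\big)}{|\dot r_j|\;\dot r_j^{\,k+2}}\,.
\end{align}
We apply the first case of Proposition \ref{Prop:Indep} to the sum over all branches and evaluate \eqref{Indep} for the function $g_1$ of a given branch, whose derivative is nonzero at almost every attained level. By the third claim in Proposition \ref{Prop:Coinc}, any further nonzero term in \eqref{Indep} is, for almost all $y$, the image of the given one under a symmetry. Translations are excluded by the choice of $J$, so there is at most one such term and it comes from a reflection. A reflection preserves $\xi$ and changes the sign of $\dot r$, so by \eqref{Coeff} both terms have the same coefficient. In either case we get $b_1=0$ almost everywhere on $A$.

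We now let $\gamma\to0$ and vary $I$. Since $\dot r_j\neq0$ almost everywhere, the preimage of a null set under $r_j$ is null. By continuity, and by periodicity if $J\neq\Z$, we conclude
\[
\xi_{j+1}\dot r_j=\xi_j\dot r_{j+1}\qquad\text{for all $j$ and $t$}\,.
\]

\step{Conclusion} We choose an open time interval on which $\dot r_0\dot r_1\neq0$ and set $\theta:=\xi_0/\dot r_0$. The last identity gives $\xi_j=\theta\dot r_j$ for all $j$ on this interval, first for almost all times and then by continuity. As both $\xi$ and $\dot r$ solve the linearized equation, $\dot\theta\dot r_j^2$ does not depend on $t$. If $\dot\theta\not\equiv0$, then $\dot r_1=p\,\dot r_0$ with a constant $p$, and hence $\Delta f(r)_1-p\,\Delta f(r)_0=0$ on the interval. This contradicts Propositions \ref{Prop:Indep} and \ref{Prop:Coinc} because $f(r_2)$ appears with coefficient $1$. So $\theta$ is constant, and $\xi=\theta\dot r$ extends to all times by uniqueness for \eqref{Lin} in an exponentially weighted sequence space.
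\end{proof}

\subsection{Periodic pulses}\label{sec:per}

Periodic pulses solve an overdetermined system of advance-delay-differential equations and can be treated by an index count.

\begin{proposition}[exclusion of periodic pulses]\label{Prop:Per}
For almost every $\la$, the chain with force $f_\la$ has no coherent solution with speed $\si>1$ and period $N\ge3$. Moreover, for each fixed $\si>1$ and almost every $\la$ it has no coherent solution with speed $\si$ and period $2$.
\end{proposition}

\begin{proof}
\step{Profile equation} A solution of period $N$ has the form $r_j(t)=R_j(j-\si t)$ with $j\in\Z/N\Z$. By periodicity, \eqref{Loc} holds with $\eps=0$. The profiles satisfy
\[
\calG(\la,\si,R):=\si^2R''-\tilde\Delta f_\la(R)=0\,,\qquad(\tilde\Delta R)_j(x):=R_{j+1}(x+1)-2R_j(x)+R_{j-1}(x-1)\,.
\]
For a small rational $a>0$ we denote by $H^s_a$ the space of all $R$ with $\cosh(ax)R\in H^s(\R)^N$ and regard $\calG$ as a map from $H^2_a$ to $H^0_a$. It is continuously differentiable with respect to $R$, $\si$, and any finite number of the $\la_i$. We distinguish two cases. In the \emph{symmetric case} the solution has a reflection symmetry. After a time shift it then satisfies $R_j(x)=R_{n-j}(-x)$ for some $n$, and we restrict both spaces to functions with this property, which we call even. In the \emph{asymmetric case} we keep the full spaces.

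\step{Fredholm index} The operator $\calL_0:=\si^2\partial_x^2-\tilde\Delta$ multiplies $e^{\mathrm i(\nu j+\kappa x)}$, where $\nu\in\frac{2\pi}N\{0,\dots,N-1\}$, by
\[
-\Big(\si\kappa-2\sin\frac{\nu+\kappa}2\Big)\Big(\si\kappa+2\sin\frac{\nu+\kappa}2\Big)\,.
\]
Since $\si>1$, each factor has exactly one real zero, which is simple, and for small $a$ there are no further zeros in the strip $|\operatorname{Im}\kappa|\le a$. The two zeros coincide only for $\nu=0$, where both vanish. By the Paley-Wiener theorem, $\calL_0$ is injective and has closed range. Its cokernel is spanned by $1$, $x$, and $N-1$ pairs of the form $\cos(\nu j+\kappa x)$, $\sin(\nu j+\kappa x)$, so the cokernel has dimension $2N$ and its even part has dimension $N$. The derivative $\calL:=\partial_R\calG$ is a compact perturbation of $\calL_0$. With $q:=\dim\ker\calL$, its cokernel has therefore dimension $q+2N$ in the asymmetric and $q+N$ in the symmetric case.

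\step{Variation of the force} An element $Y$ of the cokernel solves $\si^2Y''=f'(R)\tilde\Delta Y$ and satisfies $|Y|+|Y'|\le Ce^{a|x|}$. The function $\xi_j(t):=(\tilde\Delta Y)_j(j-\si t)$ is thus admissible in Proposition \ref{Prop:Trans}, and the pairing of $Y$ with $\partial_{\la_i}\calG=-\tilde\Delta\phi_i(R)$ equals $-\si B(\xi,\phi_i)$. If all these pairings vanish, then $\tilde\Delta Y$ is a multiple of $R'$. Moreover, $\tilde\Delta Y=0$ implies $Y''=0$ and hence $Y\in\operatorname{span}\{1,x\}$. The elements $Y$ that annihilate all $\partial_{\la_i}\calG$ therefore form a space of dimension at most $3$. In the symmetric case the bound is $1$ because $R'$ and $x$ are odd. Consequently, there are
\[
m:=q+2N-3\quad\text{(asymmetric case)}\,,\qquad m:=q+N-1\quad\text{(symmetric case)}
\]
indices $i_1,\dots,i_m$ for which the vectors $\partial_{\la_i}\calG$ are linearly independent modulo the range of $\calL$. The derivative of $\calG$ with respect to $(\la_{i_1},\dots,\la_{i_m},\si,R)$ is then a Fredholm operator whose kernel has dimension at most $q+1$, and this is less than $m$ for $N\ge3$.

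\step{Elimination of parameters} We fix $N$, $a$, the symmetry class, and the indices, for which there are countably many choices. Consider the Borel set of all zeros of $\calG$ at which the above derivative is Fredholm with a kernel of dimension less than $m$. If the remaining $\la_i$ are frozen, this set is locally contained in a $C^1$-manifold of dimension less than $m$. In fact, $\calG$ becomes a submersion after composition with a projection onto the range of its derivative. Countably many such manifolds suffice by separability, so the set projects to a null set in $[-1,1]^m$. Its projection to $[-1,1]^\N$ is an analytic and hence measurable set, and Fubini's theorem proves the first claim. If $\si$ is frozen too, the kernel has dimension $q$, which is less than $m$ also for $N=2$. This proves the second claim.
\end{proof}

For symmetric waves of period $2$, the free speed exactly compensates for the one surplus condition. A parameter count therefore cannot exclude them, and this is why \eqref{SW} allows for two profiles. We do not decide here whether such waves occur.

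\subsection{Aperiodic pulses}\label{sec:aper}

For aperiodic pulses we replace the Fredholm theory by a covering argument and by the multiplicative ergodic theorem in the following form, see \cite{GQ15} and the earlier versions \cite{Rue82,Thi87}. Let $A^{(t)}$ with $t\in\N$ be a cocycle of operators on a separable Hilbert space over an ergodic transformation of a probability space, and let its generator be strongly measurable and bounded. Suppose that the distance of $A^{(t)}$ from the compact operators is almost surely at most $e^{\kappa t+o(t)}$. Then for any $\eps>0$ there is almost surely a subspace of finite codimension whose elements $\zeta$ satisfy $\|A^{(t)}\zeta\|=O(e^{(\kappa+\eps)t})$. By ergodic decomposition, the statement also holds for non-ergodic measure-preserving maps of standard probability spaces.

\begin{proposition}[exclusion of aperiodic pulses]\label{Prop:Aper}
For almost every $\la$, the aperiodic solutions form a null set in each ergodic stationary ensemble of $f_\la$ with speed $\si>1$.
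\end{proposition}

\begin{proof}
\step{Preliminaries} We write \eqref{FPU} as $\dot z=D(f(r),v)$ with the skew-symmetric operator $D(p,q)_j:=(q_{j+1}-q_j,\,p_j-p_{j-1})$, and define
\[
\|z\|_a^2:=\sum_je^{2aj}\big(r_j^2+e^{-a}v_j^2\big)\,,\qquad0<a\le1\,.
\]
If $\dot z=Dz$, then $\tilde r_j:=e^{aj}r_j$ and $\tilde v_j:=e^{aj-a/2}v_j$ satisfy $\frac{\mathrm d}{\mathrm dt}\|z\|_a^2=-4\sinh(\frac a2)\sum_j\tilde r_j(\tilde v_j+\tilde v_{j+1})$. Hence
\begin{align}\label{Free}
\|e^{tD}\|_a\le\exp\big(2\sinh(\tfrac a2)\,|t|\big)\,.
\end{align}
We set $x(t):=x_{H/2}(z(t))$ with $\alpha=1$ and normalize the lattice shift by $0\le x(0)<1$. With $Q(t):=\operatorname{diag}(f'(r_j(t)),1)$, we consider the adjoint equation $\dot\zeta=QD\zeta$ and denote by $\xi$ the first component of $D\zeta$. Then $\xi$ solves the differential equation in \eqref{Lin}, and a direct computation shows that
\begin{align}\label{Pair}
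\dot w=D\big(Qw+(s,0)\big)\qquad\text{implies}\qquad\tfrac{\mathrm d}{\mathrm dt}\langle\zeta,w\rangle=-\sum_j\xi_js_j\,.
\end{align}
The map $\zeta\mapsto\xi$ is injective on $\ell^2$-solutions. In fact, $\xi\equiv0$ forces the second component of $D\zeta$ to be constant in $j$, so $D\zeta=0$ and $\zeta=0$.

\step{Adjoint solutions} Consider an ergodic ensemble with speed $\si>1$. The propagator $\calU(t)$ of the adjoint equation differs from $e^{tD}$ by an operator that is compact with respect to $\|\cdot\|_a$, due to Duhamel's formula and the spatial decay of $Q-1$. Shifting $\calU(t)$ back by $\lfloor x(t)\rfloor$ sites defines a cocycle over the time-one map, whose generator is bounded by \eqref{Vbound}. The shift merely multiplies the norm by $e^{-a\lfloor x(t)\rfloor}=e^{-a\si t+o(t)}$. We apply the multiplicative ergodic theorem with \eqref{Free}, and do the same for negative times with the weight reflected. For any $\eps>0$ and almost every solution, all finitely supported data $\zeta(0)$ in a subspace of finite codimension then satisfy
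\begin{align}\label{Adj}
|\zeta_j(t)|\le C\exp\Big(\big(2\sinh(\tfrac a2)+\eps\big)|t|-aj\operatorname{sgn}t\Big)\,.
\end{align}
If $2\sinh(\frac a2)+\eps<a\si$, this implies the bound in \eqref{Lin} with $\beta>0$.

Almost every solution with a reflection symmetry has a second one and is hence periodic. This follows from Poincar\'e's recurrence theorem, applied to the sets of states that have a reflection with center in a given unit time interval. Almost every aperiodic solution thus has no nontrivial symmetry, and by Proposition \ref{Prop:Trans} the map $\zeta\mapsto(B(\xi,\phi_i))_{i\in\N}$ has a kernel of dimension at most one on the infinite-dimensional space just constructed. For \emph{every} $m$ we therefore find indices $i_1,\dots,i_m$ and adjoint solutions $\zeta^1,\dots,\zeta^m$ with \eqref{Adj} such that the matrix
\[
\mathbf B:=\big(B(\xi^l,\phi_{i_{l'}})\big)_{l,l'=1}^m
\]
is invertible.

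\step{Countably many classes} Let $a\in(0,1]$ and $\si_0$ be rational numbers with
\[
b:=a\si_0-2\sinh(\tfrac a2)>0\,,
\]
and let $K_0,K_1\in\N$. We fix $C_0=C_0(K_0)>0$ such that $\|D\operatorname{diag}(q_j,1)\|_a\le C_0$ holds for all $a\le1$ whenever $|q_j|\le\sup_\la\max_{|y|\le K_0}f_\la'(y)$, and set
\[
\eps:=\frac{b}{60\,(1+C_0+b)}\,.
\]
An integer time $t$ is \emph{good} if $|z_j(t)|\le K_1e^{-a|j-x(t)|}$ for all $j$, and \emph{bad} otherwise. We denote by $\calZ$ the set of all pairs $(\la,z)$ such that $z$ is a normalized solution with force $f_\la$, such that
\begin{align}\label{Class}
\|z(t)\|\le K_0\,,\qquad|z_j(t)|\le K_1\exp\big(\eps|t|-6a|j-\si_0t|\big)\,,
\end{align}
and such that each interval $[-T,T]$ contains at most $\eps T+K_1$ bad times. Given $K_2\in\N$ and indices $i_1,\dots,i_m$, the subclass $\calZ'\subset\calZ$ consists of those pairs that admit adjoint solutions with
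\begin{align}\label{Class2}
|\zeta^l_j(t)|\le K_2\exp\big(a|j-\si_0t|-\tfrac12b|t|\big)\,,\qquad\|\mathbf B^{-1}\|\le K_2\,,
\end{align}
where $\mathbf B$ is computed with $J=\Z$.

Almost every aperiodic solution in an ergodic ensemble with $\si>1$ belongs to some class $\calZ$. To see this, we choose $K_0$ from the energy, then $a\le a_0/6$ with $a\si>2\sinh(\frac a2)$, and then $\si_0$ so close to $\si$ that $b>0$ and $12a|\si-\si_0|\le\eps$. For large $K_1$, the bound \eqref{Class} follows from \eqref{Loc}. The bound on the bad times follows from Birkhoff's theorem, since by \eqref{Loc} the probability that $t=0$ is bad tends to zero as $K_1\to\infty$. By the previous step, the solution also belongs for every $m$ to some subclass $\calZ'$ of this same class.

We show below that each class $\calZ$ has a number $d$ with the following property: if $m>8d/b$ and all parameters except $\la_{i_1},\dots,\la_{i_m}$ are frozen, then $\calZ'$ projects to a null set in $[-1,1]^m$. The projection of $\calZ'$ to $[-1,1]^\N$ is analytic, so Fubini's theorem and a countable union then complete the proof.

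\step{Estimates for one time step} Let $T\in\N$ be large and set
\[
h:=e^{-bT/2}\,,\qquad|w|_t:=e^{-a\si_0t}\|w(t)\|_a\,.
\]
We divide $[-1,1]^m$ into $O(h^{-m})$ cubes of diameter at most $h$ and consider two pairs $(\la,z)$ and $(\tilde\la,\tilde z)$ in $\calZ$ over the same cube. The difference $w:=\tilde z-z$ solves
\[
\dot w=D\big(w+Pw+(s,0)\big)\,,\qquad s:=(f_{\tilde\la}-f_\la)(\tilde r)\,,
\]
where $P$ multiplies the first component by $\int_0^1f_\la'(r_j+\theta(\tilde r_j-r_j))\dd\theta-1$ and the second by zero. Since \eqref{Class} gives $|(s,0)|_t\le Che^{\eps|t|}$, we always have
\begin{align}\label{StepBad}
|w|_{t+\theta}\le e^{C_0}|w|_t+Che^{\eps|t|}\qquad\text{for}\quad0\le\theta\le1\,.
\end{align}
Now suppose that $t$ is good for both solutions and that both have the same value $n=\lfloor x(t)\rfloor$. By Gronwall's lemma, the entries of $P$ are bounded by $Ce^{-a|j-n|}$ on $[t,t+1]$. Let $\Pi$ be the restriction to $|j-n|\le W$. Multiplication by $e^{-a|j-n|}$ is compact, so
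\[
\sup_{0\le\theta\le1}\big\|P(t+\theta)e^{\theta D}(1-\Pi)\big\|_a\quad\xrightarrow{\;W\to\infty\;}\quad0
\]
at a rate that depends only on $\calZ$. With the propagator $\calU_P$ of $D(1+P)$ we have
\[
w(t+1)=e^Dw(t)+\int_0^1\calU_P(t+1,t+\theta)\,D\Big(P(t+\theta)e^{\theta D}w(t)+\big(s(t+\theta),0\big)\Big)\dd\theta\,.
\]
By \eqref{Free}, the first term contributes at most $e^{-b}|w|_t$ to $|w|_{t+1}$. We thus find $W$ and $C_1$, depending only on $\calZ$, such that
\begin{align}\label{StepGood}
|w|_{t+1}\le e^{-3b/4}|w|_t+C_1|\Pi w|_t+Che^{\eps|t|}\,.
\end{align}

\step{Covering of $\calZ$} We sort the pairs over a given cube according to the values $\lfloor x(t)\rfloor$ and the pattern of good times for the integers $|t|\le3T$. By \eqref{Vbound} there are at most $e^{CT}$ groups, with $C$ independent of $m$. At time $-3T$, each group has diameter at most $\delta_{-3T}:=Ce^{3\eps T}$ with respect to $|\cdot|_{-3T}$.

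We refine the groups successively for $t=-3T,\dots,2T-1$. At a bad time we do nothing. At a good time we split each piece of diameter at most $\delta_t$ into parts on which
\[
C_1|\Pi w|_t\le\big(e^{-b/2}-e^{-3b/4}\big)\delta_t\,.
\]
As $\Pi$ has finite rank, the number of parts is bounded in terms of $\calZ$ alone. According to \eqref{StepGood} and \eqref{StepBad}, we can take
\[
\delta_{t+1}=e^{-b/2}\delta_t+Che^{3\eps T}\quad\text{for good $t$}\,,\qquad\delta_{t+1}=e^{C_0}\delta_t+Che^{3\eps T}\quad\text{for bad $t$}\,.
\]
There are at most $3\eps T+K_1$ bad times, and at least $T$ steps precede any $t\ge-2T$. We end up with at most $e^{dT}$ pieces per cube, where $d$ depends on $\calZ$ \emph{but not on $m$}, and within each piece we have
\begin{align}\label{Close}
|w|_t\le C\exp\big(3\eps(1+C_0+b)T\big)\big(e^{-bT/2}+h\big)\le Ch^{9/10}\qquad\text{for}\quad|t|\le2T\,.
\end{align}

\step{Gain from the absence of radiation} Let two pairs from $\calZ'$ lie in the same piece. Linearizing at the first one, we see that $w$ solves the equation in \eqref{Pair} with the source term
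\[
\sum_{l=1}^m(\tilde\la_{i_l}-\la_{i_l})\,\phi_{i_l}(r_j)+\tilde s_j\,,\qquad|\tilde s_j|\le C\big(|w_j|+h\big)|w_j|\,.
\]
By \eqref{Class} and \eqref{Class2}, the products $\langle\zeta^l,w\rangle$ vanish as $t\to\pm\infty$. Integrating \eqref{Pair} and inverting $\mathbf B$ we obtain
\[
|\tilde\la-\la|\le C\int_\R\sum_j\exp\big(a|j-\si_0t|-\tfrac12b|t|\big)\,|\tilde s_j(t)|\dd t\,.
\]
For $|t|\le2T$, estimate \eqref{Close} gives $|w_j|+h\le Ch^{9/10}e^{a|j-\si_0t|}$. Bounding the other factor $|w_j|$ by the geometric mean of this estimate and \eqref{Class}, we get
\[
|\tilde s_j(t)|\le Ch^{27/20}\exp\big(\tfrac12\eps|t|-\tfrac32a|j-\si_0t|\big)\,.
\]
For $|t|>2T$ we only use $|\tilde s_j|\le C|w_j|$ and \eqref{Class}, so these times contribute at most $Ce^{-(b-2\eps)T}$. Altogether we have $|\tilde\la-\la|\le Ch^{5/4}$ with $C$ independent of $T$. The projection of $\calZ'$ has therefore outer measure at most
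\[
C\,h^{-m}\,e^{dT}\,h^{5m/4}=C\exp\big((d-\tfrac18mb)T\big)\,,
\]
and for $m>8d/b$ this tends to zero as $T\to\infty$.
\end{proof}

\subsection{Rigidity for generic forces}\label{sec:gen}

We call $f\in\calF^2$ \emph{rigid} if each of its ergodic stationary ensembles with $|\si|>1$ is concentrated on solitary waves. By Propositions \ref{Prop:Speed}, \ref{Prop:Per}, and \ref{Prop:Aper} and by time reversal, almost every $f_\la$ is rigid. To pass to smooth forces, and later to general solutions, we need a compact phase space.

For fixed $K$ and $\alpha$, consider the pairs $(z,x)$ with $\|z\|\le K$ and $x\in\R$, modulo simultaneous integer shifts and with the topology of componentwise convergence. Collapsing all pairs with $z=0$ to a single point $*$ yields a compact metrizable space $\calY$. The function $\varrho$ is continuous on $\calY$ and vanishes only at $*$, and $V$ is continuous elsewhere. We let $*$ be at rest and evolve all other points by \eqref{FPU} and $\dot x=V$, which is equivalent to the conservation of $M$.

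This flow is jointly continuous in $f\in\calF^2$ and the initial point on the closed set where the orbit remains in $\calY$. For $z$, this follows from Gronwall's lemma in the norm $(\sum_je^{-|j|}|z_j|^2)^{1/2}$. For $x$ it follows from the continuity and strict monotonicity of $M$, and at $*$ from \eqref{Vbound}.

The norm topology and the componentwise topology have the same Borel sets. Forgetting $x$ therefore maps any ergodic invariant measure on $\calY\setminus\{*\}$ to an ergodic stationary ensemble. Conversely, any such ensemble lifts to $\calY$ via $x=x_{H/2}(z)$ if $K$ is large. By ergodic decomposition and \eqref{Coh}, a rigid force thus has the following property.
\begin{itemize}
\item[(R)] For any finite invariant measure on $\calY$, almost every point other than $*$ has a speed $\si=\lim_{t\to\infty}x(t)/t$, and if $|\si|>1$, its solution is a solitary wave with this speed.
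\end{itemize}

\begin{theorem}[generic rigidity]\label{Thm:Rigid}
A generic $f\in\calF^\infty$ is rigid, and the speeds of its non-classical supersonic solitary waves form a null set.
\end{theorem}

\begin{proof}
\step{Closed sets of non-rigid forces} Let $\alpha=1$ and $K\in\N$. We denote by $\calD_K(f)$ the set of all points in $\calY\setminus\{*\}$ whose orbit remains in $\calY$ and satisfies
\begin{align*}
|x(t)-x(0)|&\ge\big(1+\tfrac1K\big)t-K&&\text{for}\quad t\ge0\,,\\
\sum_je^{-|j-x(0)|}\,|z_{j+2}(t)-z_j(0)|^2&\ge\tfrac1K&&\text{for}\quad|t|\le2\,.
\end{align*}
The second condition excludes a neighborhood of $*$, so the graph of $\calD_K$ is closed in $\calF^2\times\calY$. Let $\calB_K$ be the set of all $f\in\calF^2$ that have an invariant probability measure $\PP$ on $\calY$ with $\PP(\calD_K(f))\ge1/K$. This set is closed. In fact, if $f_n\to f$ and the corresponding measures converge weakly, their limit is invariant for $f$ by joint continuity, and the portmanteau theorem for $\delta_{f_n}\otimes\PP_n$ preserves the inequality.

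A rigid force belongs to no $\calB_K$, due to (R) and because a supersonic solitary wave violates the second condition at $t=2/\si$. If $f$ is not rigid, some lifted ergodic ensemble with $|\si|>1$ gives positive mass to solutions that are not solitary waves. Almost all of these lie in $\calD_K(f)$ for large $K$, so $f\in\calB_K$ for large $K$. Hence $\bigcup_K\calB_K$ is precisely the set of non-rigid forces.

\step{Speeds of non-classical waves} By time reversal we only need to consider positive speeds. Let $\Sigma_K(f)$ be the set of all $\si\in[1+\frac1K,K]$ that admit a solitary wave with
\[
|z_j(t)|\le Ke^{-|j-\si t|/K}\,,\qquad\|z_{\cdot+1}(1/\si)-z(0)\|\ge\tfrac1K\,.
\]
These sets increase with $K$, and by \eqref{Loc} they exhaust the speeds $\si>1$ of non-classical waves. The graph of $\Sigma_K$ is closed by compactness. The Lebesgue measure $|\Sigma_K(f)|$ is therefore upper semicontinuous, and $\calB_K':=\{f\in\calF^2:|\Sigma_K(f)|\ge1/K\}$ is closed. If $f$ lies in no $\calB_K'$, then all $\Sigma_K(f)$ are null sets. By Proposition \ref{Prop:Per} and Fubini's theorem, this is the case for almost every $f_\la$.

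\step{Density} Fix $K$, a force in $\calF^\infty$, an integer $k\ge2$, and a compact interval around $0$. Changing the force outside this interval we obtain $f_0\in\calF^\infty$ with $\inf f_0'>0$. The family \eqref{Family} can be chosen arbitrarily close to $f_0$ in $C^k$, and almost all of its members lie outside $\calB_K\cup\calB_K'$. Since this set is closed in $\calF^2$, we can mollify such a member and restore the normalization at $0$ without entering it. The complement of $\calB_K\cup\calB_K'$ is thus open and dense in $\calF^\infty$, and we take the intersection over $K$.
\end{proof}

\subsection{Resolution of general solutions}\label{sec:res}

It remains to derive the dynamical parts of the main result. They hold for every rigid force.

\begin{theorem}[resolution]\label{Thm:Res}
Let $f\in\calF^2$ be rigid and $E,\eps>0$. There exists $T_0$ such that, for any $T\ge T_0$, every solution with $H\le E$ is $\eps$-resolved at all times in $[0,T]$ outside a set of measure $\eps T$.
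\end{theorem}

\begin{proof}
It suffices to take solutions $z^n$ with energies $H_n\le E$ and times $T_n\to\infty$, and to prove the assertion along a subsequence. We assume $\eps\le1$ and choose $K$ so that $H\le E$ implies $\|z\|\le K$. We also fix $\alpha$ and $\eta$ as in \eqref{Vsmall} with $\si'=1+\eps/4$, and $\delta>0$ with $3\delta+3\delta/\eps\le\eps$.

\step{Two uniform estimates} Both $X$ and $x_\mu$ are monotone in $\mu$, so any state with $H\le E$ satisfies
\begin{align}\label{Wass}
\int_0^H|X-x_\mu|\dd\mu=\int_\R\Big|\sum_je_j\big(1_{j>x}-\psi(j-x)\big)\Big|\dd x\le C\,.
\end{align}
Moreover, the substitution $|\mathrm d\mu|=\varrho\dd x$ together with \eqref{Vbound} and \eqref{Vsmall} gives
\begin{align}\label{Dilute}
\int_{\{\mu\,:\,\varrho\le\gamma\}}\big(|V|-\si'\big)_+\dd\mu\le C\int_\R\min\{\gamma,\psi'(x)\}\dd x\quad\xrightarrow{\;\gamma\to0\;}\quad0\,,
\end{align}
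where $\varrho$ and $V$ are evaluated at $(z,x_\mu(z))$.

\step{Limit measure} Along a subsequence, the measures
\begin{align}\label{Emp}
\PP_n:=\frac1{T_n}\int_0^{T_n}\int_0^{H_n}\delta_{(z^n(t),\,x_\mu(z^n(t)))}\dd\mu\dd t
\end{align}
converge weakly to an invariant measure $\PP$ on the compact invariant subset $\{H\le E\}$ of $\calY$. Let $S\subset\calY$ consist of the points whose solution is a supersonic solitary wave, and let
\[
F:=\big\{(z,x)\neq*\;:\;H\le E\,,\;\;|x(L)-x(0)|\ge(1+\tfrac\eps2)L\big\}\,.
\]
By (R) and \eqref{Wass} we can fix $L\ge1/\eps$ so large that $\PP(F\setminus S)\le\delta$ and
\begin{align}\label{Exc1}
\big|\{\mu\;:\;|X-x_\mu|>\tfrac14\eps L\}\big|\le\delta\qquad\text{for every state with $H\le E$}\,.
\end{align}
An orbit that starts in $F\cap\{\varrho<\varrho_0\}$ satisfies $\varrho\le\varrho_0e^{CL}$ on $[0,L]$ and $\int_0^L(|V|-\si')_+\dd s\ge\eps L/4$. Integrating \eqref{Dilute} in time, we thus find $\varrho_0>0$ such that
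\begin{align}\label{Exc2}
\big|\{\mu\;:\;(z,x_\mu)\in F\,,\;\varrho<\varrho_0\}\big|\le\delta\qquad\text{for every state with $H\le E$}\,.
\end{align}

\step{Neighborhood of the solitary waves} For $\gamma>0$ and $W\ge L$ we set $\gamma':=\min\{\gamma/4,\,\eps\gamma^2/(4K^2)\}$. Let $O$ be the set of all $(z,x)$ for which there is a supersonic solitary wave $Z$ with $\|Z(0)\|\ge\gamma$ and
\begin{align}\label{DefO}
\sup_{0\le s\le L}\Big(\|z(s)-Z(s)\|_{\ell^2(|j-x|\le7W)}+\|Z(s)\|_{\ell^2(|j-x|\ge W)}\Big)<\gamma'\,.
\end{align}
This set is open in $\{H\le E\}$, because small changes of $x$ add no sites to the two index sets. Choosing first $\gamma$ small and then $W$ large we achieve $\PP(S\setminus O)\le\delta$. The compact set $(F\cap\{\varrho\ge\varrho_0\})\setminus O$ has therefore $\PP$-measure at most $2\delta$, and $\PP_n$-measure at most $3\delta$ for large $n$. By Markov's inequality, the state $z=z^n(t)$ satisfies
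\begin{align}\label{Exc3}
\big|\{\mu\;:\;(z,x_\mu)\in F\setminus O\,,\;\varrho\ge\varrho_0\}\big|\le3\delta/\eps
\end{align}
for all $t\in[0,T_n]$ outside a set of measure $\eps T_n$. We show that $z^n$ is $\eps$-resolved at any such time.

\step{Choice of the intervals} If $(z,x)\in O$, then $\|z\|_{\ell^2(|j-x|<W)}\ge\gamma/2$. Hence there is a maximal family of points $x^l$ with $(z,x^l)\in O$ and mutual distances larger than $6W$, and it has at most $4K^2/\gamma^2$ members. The intervals $I_l:=\{j:|j-x^l|\le3W\}$ are disjoint, and \eqref{Res1} follows from \eqref{DefO} and the choice of $\gamma'$.

Any $x$ with $(z,x)\in O$ has distance at most $6W$ from some $x^l$. This distance is even less than $2W$, since the norm of $z$ on $W\le|j-x^l|\le7W$ is less than $\gamma'$. If $(z,x_\mu)\in O$ and $|X-x_\mu|\le\eps L/4$, we therefore have $X\in I_l$ for some $l$.

Finally we discard the parcels in \eqref{Exc2} and \eqref{Exc3}, as well as those in \eqref{Exc1} at the times $t$ and $t+L$. Their total measure is at most $\eps$. Any remaining parcel that lies in none of the intervals satisfies $(z,x_\mu)\notin O$ and hence $(z,x_\mu)\notin F$. This gives $|X(\mu,t+L)-X(\mu,t)|\le(1+\eps)L$ and proves \eqref{Res2}.
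\end{proof}

\begin{theorem}[emergence of a solitary wave]\label{Thm:Emerge}
Let $f\in\calF^2$ be rigid, $\si_0>1$, and $z$ be a solution with $\limsup_{t\to\infty}\sum_{j\ge\si_0t}e_j(t)>0$. Then there exist a solitary wave $Z$ with speed at least $\si_0$ and energy at most $H$, times $t_n\to\infty$, and integers $j_n$ such that $z_{j_n+j}(t_n)\to Z_j(0)$ for every $j$.
\end{theorem}

\begin{proof}
We choose $\mu_0>0$ and $T_n\to\infty$ with $\sum_{j\ge\si_0T_n}e_j(T_n)\ge\mu_0$, and fix $\alpha$ and $\eta$ as in \eqref{Vsmall} for some $\si'\in(1,\si_0)$. We define $\PP_n$ by \eqref{Emp} with $z^n=z$ and with $\mu_0$ in place of $H_n$, and pass to a weak limit $\PP$. For $\mu<\mu_0$ we have $x_\mu(z(T_n))\ge\si_0T_n-C_\mu$, so Fatou's lemma gives the first inequality in
\[
(\si_0-\si')\mu_0\le\liminf_{n\to\infty}\int(V-\si')\dd\PP_n\le\int_{\calY\setminus\{*\}}(V-\si')\dd\PP=\int_{\calY\setminus\{*\}}(\si-\si')\dd\PP\,.
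\]
The second inequality follows from \eqref{Dilute} and the continuity of $V$ away from $*$, and the equality is Birkhoff's theorem. Since $\PP$ has total mass $\mu_0$, we have $\si\ge\si_0$ on a set of positive measure. By (R), the support of $\PP$ thus contains a point whose solution is a solitary wave with such a speed. Each neighborhood of this point has $\PP_n$-measure bounded from below for large $n$ and is hence visited at arbitrarily late times. The energy bound follows from Fatou's lemma.
\end{proof}

\appendix
\section{Proof of Proposition \ref{Prop:Speed}}\label{app}

\step{Existence of the speed} In an ergodic ensemble, the energy $H$ is almost surely constant. For $0<\mu<H$, the velocity $V(z,x_\mu(z))$ is bounded and invariant under lattice shifts. Birkhoff's theorem thus provides a constant $\si_\mu$ such that almost surely $x_\mu(z(t))/t\to\si_\mu$ as $t\to\pm\infty$. The difference $x_\mu-x_{\mu'}$ is also shift invariant, so its distribution does not depend on $t$ and we conclude $\si_\mu=\si_{\mu'}=:\si$. Since $\psi(0)=\frac12$, each of the regions $j\ge x_\mu$ and $j\le x_{H-\mu}$ contains energy at most $2\mu$. Letting $\mu\to0$ along a sequence we obtain \eqref{Coh}.

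\step{Exponential localization} Let $z$ be coherent with speed $\si>1$. We fix $\si'\in(1,\si)$, choose $\alpha$ and $\eta$ as in \eqref{Vsmall}, and let $0<\eps<\si-\si'$. By \eqref{Coh} and the continuity of $t\mapsto z(t)\in\ell^2$, the inequality $|r_j(t)|>\eta$ implies $|j-\si t|\le\eps|t|+C_\eps$. Along the line $x(t):=j_0+\si'(t-t_0)$, we therefore deduce from \eqref{Balance} and \eqref{Vsmall} that
\[
\tfrac{\mathrm d}{\mathrm dt}M\big(z(t),x(t)\big)\le C_\eps\exp\Big(\alpha\big(\si t+\eps|t|-x(t)\big)\Big)\,.
\]
As $t\to-\infty$, the line lies to the right of $\si t$ at a distance proportional to $|t|$, so $M\to0$ by \eqref{Coh}. Integration over $(-\infty,t_0]$ yields
\[
e_{j_0}(t_0)\le2M\big(z(t_0),j_0\big)\le C_\eps\exp\Big(\alpha\big(\eps|t_0|-(j_0-\si t_0)\big)\Big)\,.
\]
Since $\eps$ is arbitrarily small and $|z_j|^2\le Ce_j$, this proves \eqref{Loc} for $j\ge\si t$ with $a_0=\alpha/2$. The estimate for $j\le\si t$ follows by applying the same argument to the reflected solution. \qed

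\end{document}
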